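\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage[shortlabels]{enumitem}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\dom}[1]{\mathscr D(#1)}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Dir}{\mathbf D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
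\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}[theorem]{Assumption}

\title{Decomposition of Dirichlet Forms\\ into One-Dimensional Strings and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every symmetric Dirichlet form over a $\sigma$-finite standard measure space is a superposition of Kre\u{\i}n strings, that is, of time changes of one-dimensional Brownian motion. The representation identifies the domain of the form as well as its values. If the form is quasi-regular and strongly local, its energy measures are moreover integrals of one-dimensional Dirichlet energies along continuous arcs. As an application we obtain a necessary and sufficient condition for the closability of gradient forms in any dimension, finite or infinite, which extends Hamza's theorem on the line.
\end{abstract}

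\noindent\emph{MSC:} 31C25; secondary: 60J46, 60J60, 46E35.

\noindent\emph{Keywords:} Dirichlet forms, superposition, direct integral, Kre\u{\i}n strings, closability.

\section{Introduction}

Let $(X,\mathcal X,\mu)$ be a standard Borel space with a $\sigma$-finite measure, and let $(E,\dom E)$ be a symmetric Dirichlet form on $L^2(\mu)$, set equal to $+\infty$ outside its domain. There are two elementary sources of such forms.
\begin{itemize}
\item \emph{Strings.} An open interval $I\subset\R$ and a finite non-zero measure $m$ on $I$ define
\begin{equation}\label{eq:string}
S_{I,m}(w):=\inf\Big\{\int_\R|h'|^2\dd t\ :\ h\in AC_{\rm loc}(\R),\ h=w\ \text{$m$-a.e.},\ h=0\text{ on }\R\setminus I\Big\}.
\end{equation}
This is the form of a Brownian motion, killed on leaving $I$ and time-changed by $m$. It is the subject of the classical theory of Feller and Kre\u{\i}n, see \cite{KK} and \cite{CF}.
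\item \emph{Superpositions.} If $\mu=\int\mu_\zeta\dd\nu(\zeta)$ and $E_\zeta$ is a Dirichlet form on $L^2(\mu_\zeta)$ depending measurably on $\zeta$, then $\int E_\zeta\dd\nu(\zeta)$ is a Dirichlet form on $L^2(\mu)$ whenever it is finite on a dense set \cite[\S V.3.1]{BH}.
\end{itemize}

The ergodic decomposition of Dello Schiavo \cite{DS}, see also \cite{Kuw,DSW}, runs the second construction backwards. It writes a form as a superposition of irreducible forms carried by mutually singular measures. It gives no information on the irreducible components themselves, such as Brownian motion on $\R^d$ or on a fractal.

If the measures $\mu_\zeta$ may overlap, however, an irreducible form can split further. The Dirichlet integral on $\R^d$ is an integral of one-dimensional Dirichlet integrals along lines, and $H^1(\R^d)$ consists of the square-integrable functions for which this integral is finite. The same slicing underlies the construction of Dirichlet forms on infinite-dimensional vector spaces in \cite{AR}. A general state space has no lines. The Beurling--Deny formula \cite{BD,FOT} still resolves the jumping and killing parts of a regular form into two-point and one-point forms, but it offers no such resolution of the diffusion part, and it does not say which data produce a \emph{closed} form.

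One is led to ask which Dirichlet forms can be built out of one-dimensional ones. We show that all of them can (Theorem~\ref{t:main}).

\begin{theorem*}
Let $E$ be any symmetric Dirichlet form on $L^2(\mu)$. Then there exist
\begin{enumerate}[$(i)$]
\item a $\sigma$-finite standard measure space $(Z,\mathcal Z,\nu)$;
\item a measurable family of strings $(I_\zeta,m_\zeta)_{\zeta\in Z}$;
\item a measurable family of maps $\gamma_\zeta\colon I_\zeta\to X$;
\end{enumerate}
such that
\[
\mu=\int_Z(\gamma_\zeta)_\sharp m_\zeta\dd\nu(\zeta)\qquad\text{and}\qquad
E(u)=\int_Z S_{I_\zeta,m_\zeta}(u\circ\gamma_\zeta)\dd\nu(\zeta),\quad u\in L^2(\mu).
\]
In particular, $u\in\dom E$ if and only if the last integral is finite. If $E$ is strongly local, the strings may be chosen to be diffusions. Conversely, every densely defined functional of this type is a Dirichlet form.
\end{theorem*}

No topology, regularity, locality or carr\'e du champ is assumed. In the language of \cite{DS}, every Dirichlet form is the diagonal restriction of a direct integral of strings. We also obtain the following.
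\begin{itemize}
\item \emph{A representation of diffusions by arcs} (Theorem~\ref{t:arcs}). If $E$ is quasi-regular and strongly local, there is a single measure $\pi$ on continuous injective curves such that
\[
E(u)=\int\!\!\int_0^1|(\tilde u\circ\gamma)'|^2\dd t\dd\pi(\gamma),\qquad u\in\dom E,
\]
where $\tilde u$ is a quasi-continuous version of $u$. The same holds for the energy measures.
\item \emph{A Hamza theorem in every dimension} (Theorem~\ref{t:hamza}). The form $\int\scal{A\nabla u}{\nabla u}\dd\mu$ on $C^\infty_c(\R^d)$ is closable on $L^2(\mu)$ if and only if
\[
A\,\mu=\int\gamma_\sharp(\dot\gamma\otimes\dot\gamma\dd t)\dd\pi(\gamma)
\]
for some measure $\pi$ on $H^1([0,1];\R^d)$. The analogous statement holds on Banach spaces.
\item \emph{A description of the ergodic components and of the semigroup} (Corollaries~\ref{c:inv} and~\ref{c:product}). A set is invariant exactly when almost no string is shared between it and its complement. Every symmetric Markov semigroup is a limit of dynamics which repeatedly choose a string through the current point and move along it for a short time.
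\end{itemize}

The proof is guided by electrical networks. Apply a potential $f$ to the conductor described by $E$, and cut the conductor along the lines of current. The resulting wires have less energy than $E$, but they have the same energy on $f$. The main observation is that what remains after removing most of the material of these wires is \emph{again a Dirichlet form}, comparable to $E$. We may thus apply a new potential to the remainder and continue. Two difficulties arise. Lines of current can run inside $\mu$-negligible sets, where elements of $L^2(\mu)$ have no values; we repair this by inserting infinitely many small detours. Furthermore, an infinite sum of wires can agree with $E$ on $\dom E$ and still have a larger domain; we exclude this by choosing the potentials through convex duality.

\paragraph{Plan of the work}
Strings, their superpositions, and two auxiliary notions (networks and paths) are discussed in \S\ref{s:strings}. We construct lines of current in \S\ref{ss:flow} and detours in \S\ref{ss:detours}. The decomposition is proved on compact spaces in \S\ref{ss:compact} and in general in \S\ref{ss:general}. The representation by arcs is in \S\ref{ss:arcs}. Examples and applications follow in \S\ref{ss:examples} and \S\ref{ss:appl}. A standard reduction to compact state spaces is recalled in the Appendix.

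\paragraph{Bibliographical note}
Decomposing the current of \emph{one} potential into paths is a classical idea. For finite networks see Duffin \cite{Duf} and Berman--Konsowa \cite{BK}, and for jump processes see den Hollander--Jansen \cite{dHJ}, whose construction we adapt in the first step of Proposition~\ref{p:flow}. Its continuous counterpart is Smirnov's decomposition of normal currents \cite{Smi,PS}. Eriksson-Bique and Murugan \cite{EM} associate normal currents with functions in the domain of the generator of a local form, in their proof of the energy image density conjecture. What is new here is the simultaneous representation of \emph{all} functions, together with the identification of the domain.

Closability on the line was characterized by Hamza \cite{Ham}, see \cite[Thm.~3.1.6]{FOT}. In higher dimension, Hamza's condition along parallel lines is sufficient \cite{AR}, but along the coordinate directions it is not necessary \cite{Pug}; see \cite[\S2.6]{Bog} for an account of the problem. Closability of the full gradient forces $\mu$ to be absolutely continuous \cite{DLP,ABM}, which is not sufficient. The closest criterion known to us concerns $A=\mathrm{Id}$: closability means that the tangent bundle of $\mu$ in the sense of \cite{BBS} has full rank, and Lu\v{c}i\'c, Pasqualetto and Rajala \cite{LPR} describe this bundle by velocities of test plans. That description identifies the \emph{directions} available to curves, whereas Theorem~\ref{t:hamza} recovers the matrix $A\mu$ itself.

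\section{Strings and Superpositions}\label{s:strings}

All functions are real-valued. Measure spaces are standard Borel and $\sigma$-finite. We use the words \emph{random} and \emph{law} also for finite measures which are not normalized.

\subsection{Dirichlet forms}
Non-negative quadratic forms are extended by $+\infty$ outside their domain, so that a form is closed if and only if it is lower semicontinuous. For a Dirichlet form $E$ on $L^2(\mu)$ we write $E_\alpha:=E+\alpha\|\cdot\|^2$, and we denote by $L$, $T_t$ and $G_\beta$ its generator, semigroup and resolvent. The domain $\dom E$ carries the separable Hilbert norm $E_1^{1/2}$.

Set $\Delta u(x,y):=u(y)-u(x)$. We recall from \cite[\S\S1.3--1.4]{FOT} that the bounded forms $E^{(\beta)}(u,v):=\beta\scal{u-\beta G_\beta u}{v}$ satisfy $E^{(\beta)}(u)\uparrow E(u)$ as $\beta\uparrow\infty$ for every $u\in L^2(\mu)$, and that
\begin{equation}\label{eq:yosida}
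E^{(\beta)}(u)=\frac12\int(\Delta u)^2\dd J_\beta+\beta\int u^2\,(1-\beta G_\beta1)\dd\mu .
\end{equation}
Here $J_\beta$ is a symmetric measure on $X\times X$ with marginals at most $\beta\mu$. Fatou's Lemma in \eqref{eq:yosida} gives the \emph{Fatou property} (cf.~\cite{Sch}):
\begin{equation}\label{eq:fatou}
u_n,u\in L^2(\mu),\quad u_n\to u\ \text{ $\mu$-a.e.}\quad\Longrightarrow\quad E(u)\le\liminf_n E(u_n).
\end{equation}
We call $E$ \emph{strongly local} if $E(|u-c|-|c|)=E(u)$ for all $u\in\dom E$ and $c\in\R$, cf.~\cite[\S I.5.1]{BH}. For a quasi-regular form this is the usual notion: the jumping and killing measures vanish.

\subsection{Superposition of strings}
For $h\in AC_{\rm loc}(\R)$ put $\Dir(h):=\int_\R|h'|^2\dd t$. Then
\begin{equation}\label{eq:holder}
|h(t)-h(s)|^2\le|t-s|\,\Dir(h).
\end{equation}
Hence a sequence $(h_n)$ with $\Dir(h_n)$ bounded, and with $h_n(t_n)$ bounded for some bounded sequence $(t_n)$, has a locally uniformly convergent subsequence. Moreover, $\Dir$ is lower semicontinuous for this convergence. We refer to these two facts as \emph{compactness}.

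\begin{definition}[Strings]
A \emph{string} is a pair $(I,m)$, where $I\subset\R$ is an open interval, possibly unbounded, and $m$ is a finite non-zero Borel measure concentrated on $I$. Its energy $S_{I,m}$ is defined on Borel functions by \eqref{eq:string}. The string is a \emph{diffusion} if the support of $m$ in $\R$ is an interval, possibly a point, containing the finite endpoints of $I$.
\end{definition}

By compactness, $S_{I,m}$ is lower semicontinuous for $m$-a.e.\ convergence. It is quadratic, it decreases under normal contractions, and it is finite on $C_c^\infty(I)$. Thus it is a Dirichlet form on $L^2(m)$. When finite, the infimum in \eqref{eq:string} is attained by a unique $h$, which is linear in $w$. This $h$ is affine on the bounded components of $I\setminus\supp m$ and constant on the unbounded ones.

\begin{definition}[Superpositions]\label{d:super}
A \emph{superposition of strings} over $(X,\mu)$ consists of a measure space $(Z,\nu)$, strings $(I_\zeta,m_\zeta)_{\zeta\in Z}$, and a measurable map $Z\times\R\ni(\zeta,t)\mapsto\gamma_\zeta(t)\in X$, such that
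\begin{enumerate}[$(a)$]
\item the endpoints of $I_\zeta$, and $m_\zeta(B)$ for Borel $B\subset\R$, are measurable in $\zeta$;
\item $\mu=\int_Z\mu_\zeta\dd\nu(\zeta)$, where $\mu_\zeta:=(\gamma_\zeta)_\sharp m_\zeta$.
\end{enumerate}
Its \emph{energy} is $u\mapsto\int_ZS_\zeta(u\circ\gamma_\zeta)\dd\nu(\zeta)$, where $S_\zeta:=S_{I_\zeta,m_\zeta}$.
\end{definition}

\begin{proposition}\label{p:converse}
The energy of a superposition of strings is a well-defined closed quadratic form on $L^2(\mu)$, and it decreases under normal contractions. If its domain is dense, it is a Dirichlet form.
\end{proposition}

\begin{proof}
Let $\mathcal H$ be the countable set of bounded piecewise affine functions whose graphs have finitely many vertices, all rational. By compactness and approximation,
\[
S_{I,m}(w)=\sup_n\inf_{h\in\mathcal H}\Big(\Dir(h)+n\int(|h-w|\wedge1)\dd m+n\int_{\R\setminus I}(|h|\wedge1)\,e^{-|t|}\dd t\Big).
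\]
Thus $\zeta\mapsto S_\zeta(w(\zeta,\cdot))$ is measurable for measurable $w$ on $Z\times\R$. By $(b)$, a $\mu$-negligible set is $\mu_\zeta$-negligible for a.e.\ $\zeta$. Hence the energy depends only on the $\mu$-class of $u$, and it is lower semicontinuous for $\mu$-a.e.\ convergence by Fatou's Lemma. The other properties are inherited from the $S_\zeta$.
\end{proof}

\subsection{Networks}
We shall first construct the strings without their measures $m_\zeta$. For a non-empty finite or countable family of points $(t_i,a_i)\in\R^2$ set
\[
F\big((t_i,a_i)_i\big):=\inf\{\Dir(h):h(t_i)=a_i\text{ for all }i\}\in[0,\infty].
\]

\begin{lemma}\label{l:F}
\begin{enumerate}[$(i)$]
\item On families of a given finite size, $F$ is lower semicontinuous.
\item The value of $F$ on a countable family is the supremum of its values on finite subfamilies.
\item If $F$ is finite, there is a unique minimizer, called the \emph{interpolant}. It is the continuous function with $h(t_i)=a_i$ which is affine on the bounded components, and constant on the unbounded components, of the complement of $\overline{\{t_i\}_i}$. It is linear in $(a_i)_i$, and it is the locally uniform limit of the interpolants of the first $n$ points.
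\end{enumerate}
\end{lemma}

\begin{proof}
Compactness gives $(i)$, $(ii)$, and the fact that limit points of minimizers for the first $n$ points are minimizers for the whole family. A competitor is determined on $\overline{\{t_i\}_i}$ by continuity, and the shape of a minimizer elsewhere follows from Jensen's inequality.
\end{proof}

\begin{definition}[Networks]
A \emph{network} on $(X,\mu)$ is a measure space $(\Omega,P)$ with countably many measurable maps $(t_i,x_i)\colon\Omega\to\R\times X$, called \emph{marks}, such that $(x_i)_\sharp P\ll\mu$ for every $i$. Its \emph{energy} is
\[
N(u):=\int_\Omega F\big((t_i,u(x_i))_i\big)\dd P,\qquad u\in L^2(\mu).
\]
The network is \emph{gapless} if $\overline{\{t_i\}_i}$ is an interval $P$-a.e.
\end{definition}

By Lemma~\ref{l:F} and Fatou's Lemma, $N$ is a closed quadratic form on $L^2(\mu)$. Positive multiples and countable sums of energies of (gapless) networks are again such: one rescales $P$ and takes disjoint unions. The empty network has energy $0$.

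\subsection{Subordinate forms}

\begin{assumption}\label{ass}
$K$ is a compact metric space, $\lambda$ is a finite Borel measure on $K$ with full support, and $\cC\subset C(K)$ is a uniformly dense vector lattice containing the constants.
\end{assumption}

This assumption is in force until the end of \S\ref{ss:compact}. A Dirichlet form $E$ on $L^2(\lambda)$ is \emph{admissible} if $\cC$ is a dense subset of $\dom E$ and $E(1)=0$. In this case $\beta G_\beta1=1$, so the last term in \eqref{eq:yosida} vanishes. For a quadratic form $Q$ on $\cC$ put
\[
Q^\natural(u):=-Q(u^+,u^-)=\tfrac14\big(Q(u)-Q(|u|)\big),\qquad u\in\cC .
\]
An admissible form has $E^\natural\ge0$. We call it \emph{jump-free} if $E^\natural=0$. We write
\[
W\preceq Q\quad\text{if}\quad W(u)\le Q(u)\ \text{ and }\ W^\natural(u)\le Q^\natural(u)\quad\text{for all }u\in\cC.
\]

\begin{lemma}[Subtraction]\label{l:subtract}
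Let $E$ be admissible, and let $W$ be a non-negative quadratic form on $\cC$ with $W\preceq aE$ for some $a\in(0,1)$. Extend $W$ to $\dom E$ by continuity. Then $R:=E-W$, with domain $\dom E$, is admissible. It is jump-free if $E^\natural=W^\natural=0$.
\end{lemma}

\begin{proof}
Since $(1-a)E\le R\le E$, the form $R$ is closed, $\cC$ is dense in its domain, and $R(1)=0$. Since $R^\natural\ge0$, we have $R(|u|)\le R(u)$ on $\cC$, and then on $\dom E$ by density and lower semicontinuity. By convexity $R(u^+)\le R(u)$. Finally $u\wedge1=1-(1-u)^+$ and $R(1)=0$ give $R(u\wedge1)\le R(u)$.
\end{proof}

Let $E$ be admissible. A finite measure $\sigma\ge0$ on $K$ has \emph{finite energy} if $u\mapsto\sigma(u):=\int u\dd\sigma$ is $E_1^{1/2}$-bounded on $\cC$. This functional then extends to $\dom E$, and for $\alpha>0$ the potential $U_\alpha\sigma\in\dom E$ is defined by $E_\alpha(U_\alpha\sigma,\cdot)=\sigma(\cdot)$. The next lemma is standard.

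\begin{lemma}\label{l:potential}
Let $\sigma$ have finite energy. Then $\sigma^\alpha:=\alpha U_\alpha\sigma\cdot\lambda$ is a non-negative measure of finite energy with the same mass as $\sigma$, and $\sigma^\alpha(v)=\sigma(\alpha G_\alpha v)$ for $v\in L^2(\lambda)$. As $\alpha\to\infty$, we have $\sigma^\alpha\to\sigma$ weakly and $E(U_\alpha\sigma)\to0$.
\end{lemma}

\begin{proof}
We have $\scal{U_\alpha\sigma}{v}=E_\alpha(U_\alpha\sigma,G_\alpha v)=\sigma(G_\alpha v)$. If $u_n\in\cC$ and $u_n\to u\ge0$ in $\dom E$, then $|u_n|\to u$ weakly in $\dom E$, so that $\sigma(u)\ge0$. Hence $\sigma^\alpha\ge0$. Taking $v=1$ gives the mass. Since $\alpha G_\alpha v\to v$ in $\dom E$ for $v\in\cC$, we obtain the weak convergence. Finally, $E_\alpha(U_\alpha\sigma)=\sigma(U_\alpha\sigma)$ is bounded for $\alpha\geq1$. Thus $U_\alpha\sigma\to0$ in $L^2(\lambda)$ and weakly in $\dom E$, and so $\sigma(U_\alpha\sigma)\to0$.
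\end{proof}

\subsection{Paths}
To treat jumps and continuous motion together, we identify $K$ with the closed set of Dirac masses in the compact space $\mathscr P(K)$ of probability measures. A jump from $x$ to $y$ is then replaced by the segment from $\delta_x$ to $\delta_y$.

\begin{definition}[Paths]
A \emph{path} consists of a \emph{duration} $\ell\in[0,\infty)$ and a continuous map $\omega\colon[0,\infty)\to\mathscr P(K)$, constant on $[\ell,\infty)$, such that $\omega_0,\omega_\ell\in K$ and $\omega$ is affine on every component of the open set $O_\omega:=\{t:\omega_t\notin K\}$. The set of paths is denoted by $\cW$.
\end{definition}

For $u\in C(K)$ set $u_\omega(t):=\int u\dd\omega_t$ and
\[
e_\omega(u):=\int_0^\ell|u_\omega'|^2\dd t,\qquad
j_\omega(u):=-\int_{O_\omega}(u^+)_\omega'\,(u^-)_\omega'\dd t,
\]
with $e_\omega(u):=\infty$ if $u_\omega$ is not absolutely continuous. A segment from $x$ to $y$ of duration $s$ contributes
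\begin{equation}\label{eq:segment}
\frac{\Delta u(x,y)^2}{s}\ \text{ to }e_\omega(u),\qquad
\frac{-\Delta u^+\Delta u^-(x,y)}{s}=\frac{u^+(x)u^-(y)+u^+(y)u^-(x)}{s}\ \text{ to }j_\omega(u).
\end{equation}
In particular the integrand of $j_\omega(u)$, including the sign, is non-negative. Both functionals are additive under concatenation and invariant under time reversal. Both are divided by $c$ when the path is slowed down by a factor $c$.

\begin{lemma}\label{l:paths}
\begin{enumerate}[$(i)$]
\item $\cW$ is closed in $[0,\infty)\times C([0,\infty);\mathscr P(K))$, hence Polish. The functions $\omega\mapsto e_\omega(u)$ and $\omega\mapsto j_\omega(u)$ are lower semicontinuous.
\item Let $\pi$ be a finite measure on $\cW$ such that $W_\pi(u):=\int e_\omega(u)\dd\pi(\omega)$ is finite on $\cC$. Then $W_\pi^\natural(u)=\int j_\omega(u)\dd\pi(\omega)$. If $W_\pi^\natural=0$, then $\pi$-a.e.\ path takes its values in $K$.
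\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ Let paths $\omega^n$ converge to $\omega$ locally uniformly, with converging durations. A compact interval on which $\omega$ avoids $K$ lies in $O_{\omega^n}$ for all large $n$. Hence $\omega$ is affine on it, and $(u^\pm)'_{\omega^n}\to(u^\pm)'_\omega$ in its interior. This shows that $\omega\in\cW$, and by Fatou's Lemma that $j_\omega(u)$ is lower semicontinuous. The assertion on $e_\omega(u)$ is the lower semicontinuity of $\Dir$.

$(ii)$ At each $t\in(0,\ell)\setminus O_\omega$, one of the non-negative functions $(u^\pm)_\omega$ vanishes, and so does its derivative if it exists. Therefore $e_\omega(u^+,u^-)=-j_\omega(u)$ whenever $e_\omega(u^\pm)<\infty$. For the last assertion, apply \eqref{eq:segment} to a countable uniformly dense subset of $\cC$.
\end{proof}

\section{Decomposition into strings}

\subsection{Lines of current}\label{ss:flow}

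\begin{proposition}\label{p:flow}
Let $E$ be admissible, let $f\in\dom E$, and let $\sigma_0,\sigma_1$ be measures of finite energy with
\[
E(f,u)=\sigma_1(u)-\sigma_0(u),\qquad u\in\cC.
\]
Then there is a finite measure $\pi$ on $\cW$ under which $\omega_0$ has law $\sigma_0$, $\omega_\ell$ has law $\sigma_1$, and
\[
\int\ell\dd\pi\le E(f),\qquad W_\pi\preceq E .
\]
\end{proposition}

\begin{proof}
Taking $u=1$ shows that $\sigma_0$ and $\sigma_1$ have the same mass. Fix a Borel version of $f$.

\paragraph{1. Discrete currents}
For $\beta>0$ let $\Phi:=(\Delta f)^+J_\beta$. This is a finite measure on $K\times K$; call its marginals $\Phi_{\rm out}$ and $\Phi_{\rm in}$. For bounded Borel $v$, the symmetry of $J_\beta$ and Lemma~\ref{l:potential} give
\[
\int\Delta v\dd\Phi=E^{(\beta)}(f,v)=E(f,\beta G_\beta v)=\sigma_1^\beta(v)-\sigma_0^\beta(v).
\]
Thus $\kappa:=\sigma_0^\beta+\Phi_{\rm in}=\sigma_1^\beta+\Phi_{\rm out}$. Write $\Phi(\mathrm dx,\mathrm dy)=\kappa(\mathrm dx)\,p(x,\mathrm dy)$ with a sub-Markov kernel $p$. Then
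\[
\kappa=\sigma_0^\beta+\kappa p,\qquad (1-p(\cdot,K))\,\kappa=\sigma_1^\beta .
\]
Run the Markov chain with initial law $\sigma_0^\beta$ and kernel $p$, which stops at $x$ with probability $1-p(x,K)$. Iterating the first identity, its occupation measure $\kappa':=\sum_{n\ge0}\sigma_0^\beta p^n$ is at most $\kappa$. In particular the chain stops after finitely many steps. Its last state has law $(1-p(\cdot,K))\kappa'\le\sigma_1^\beta$, and equality holds because the masses agree. The intensity measure of its steps is $\kappa'(\mathrm dx)\,p(x,\mathrm dy)\le\Phi$.

\paragraph{2. Parametrization by the potential}
Almost every step $(x,y)$ has $\Delta f(x,y)>0$. Replace it by the segment from $\delta_x$ to $\delta_y$ of duration $\Delta f(x,y)$, and let $\pi_\beta$ be the law of the resulting path. By \eqref{eq:segment} and the symmetry of $J_\beta$, for $u\in\cC$,
\begin{align*}
\int\ell\dd\pi_\beta&\le\int_{\{\Delta f>0\}}(\Delta f)^2\dd J_\beta=E^{(\beta)}(f)\le E(f),\\
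\int e_\omega(u)\dd\pi_\beta&\le\int_{\{\Delta f>0\}}(\Delta u)^2\dd J_\beta\le E^{(\beta)}(u)\le E(u),\\
\int j_\omega(u)\dd\pi_\beta&\le\int_{\{\Delta f>0\}}(-\Delta u^+\Delta u^-)\dd J_\beta\le-E^{(\beta)}(u^+,u^-).
\end{align*}
The last quantity tends to $E^\natural(u)$ as $\beta\to\infty$.

\paragraph{3. Passage to the limit}
Let $(u_k)\subset\cC$ be uniformly dense, and choose $c_k>0$ with $\sum_kc_kE(u_k)<\infty$. By \eqref{eq:holder} and the Arzel\`a--Ascoli Theorem, $\ell+\sum_kc_ke_\omega(u_k)$ has compact sublevel sets in $\cW$. Its integrals against the $\pi_\beta$ are bounded, and all $\pi_\beta$ have the same mass. Hence $\pi_\beta$ converges weakly to some $\pi$ along a sequence $\beta\to\infty$. The three estimates pass to the limit by Lemma~\ref{l:paths}, and the laws of the endpoints do so by Lemma~\ref{l:potential}.
\end{proof}

\subsection{Detours}\label{ss:detours}
For $f\in\dom L$, Proposition~\ref{p:flow} applies with
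\begin{equation}\label{eq:charges}
\sigma_0=(Lf)^+\lambda,\qquad\sigma_1=(Lf)^-\lambda .
\end{equation}
The endpoints of the paths may then serve as marks of a network. Intermediate points in general may not. For instance, if $E$ is the sum of the Dirichlet integral on a square and of the Dirichlet integral on one of its sides, part of the current runs along that side, which is negligible. We therefore attach small loops to the paths, leading to points with absolutely continuous law.

\begin{lemma}[Loops]\label{l:loops}
Let $E$ be admissible, let $\sigma$ have finite energy, and let $\eps>0$. There is a finite measure $\pi$ on paths with $\omega_0=\omega_\ell$ and $\omega_{\ell/2}\in K$ such that $\omega_0$ has law $\sigma$, the law of $\omega_{\ell/2}$ is absolutely continuous with respect to $\lambda$, and
\[
\int\ell\dd\pi\le\eps,\qquad W_\pi\preceq\eps E,\qquad
\int|u(\omega_{\ell/2})-u(\omega_0)|\dd\pi\le\eps E(u)^{1/2}\quad(u\in\cC).
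\]
\end{lemma}

\begin{proof}
Apply Proposition~\ref{p:flow} with $f=U_\alpha\sigma$, $\sigma_0=\sigma^\alpha$ and $\sigma_1=\sigma$. Run each path first backwards and then forwards, slowed down by the factor $2/\eps$. The law $\pi$ of this loop satisfies $W_\pi\preceq\eps E$, and the midpoint has law $\sigma^\alpha$. Moreover $\int\ell\dd\pi\le4\eps^{-1}E(U_\alpha\sigma)$, which is at most $\eps$ for large $\alpha$ by Lemma~\ref{l:potential}. The last estimate follows from the other two by \eqref{eq:holder} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{proposition}\label{p:key}
Let $E$ be admissible, $f\in\dom L$ and $\eps\in(0,1)$. There is a network on $(K,\lambda)$ whose energy $N$ satisfies
\begin{enumerate}[$(i)$]
\item $N\preceq(1+\eps)E$;
\item $\scal{Lf}{u}^2\le(E(f)+\eps)\,N(u)$ for every $u\in L^2(\lambda)$.
\end{enumerate}
If $E$ is jump-free, then the network is gapless and $N^\natural=0$.
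\end{proposition}

\begin{proof}
Let $\pi$ be given by Proposition~\ref{p:flow} with \eqref{eq:charges}. Let $(\Omega,P)$ be the product of $(\cW,\pi)$ with countably many copies of the unit interval, and let $\omega^1$ be the first coordinate. Fix a sequence $(\varphi_k)\subset\cC$ dense in $\dom E$, and an enumeration $(q_i)$ of the non-negative rationals.

We construct random paths $\omega^n$, each depending on finitely many coordinates of $\Omega$ and starting at $\omega^1_0$. Their durations $\ell_n$ and energies $W_n:=\int e_{\omega^n}\dd P$ will satisfy
\begin{equation}\label{eq:induction}
\int\ell_n\dd P\le E(f)+(1-2^{1-n})\eps,\qquad W_n\preceq\big(1+(1-2^{1-n})\eps\big)E .
\end{equation}
Each $\omega^n$ carries finitely many marks, that is, pairs $(t,x)$ with $t\le\ell_n$ and $\omega^n_t=x\in K$. The marks of $\omega^1$ are $(0,\omega^1_0)$ and $(\ell_1,\omega^1_{\ell_1})$.

\paragraph{1. Base points}
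Given $\omega^n$, set
\[
\tau_{n,i}:=\max\{t\le q_i\wedge\ell_n:\omega^n_t\in K\},\qquad y_{n,i}:=\omega^n_{\tau_{n,i}} .
\]
The time $\tau_{n,i}$ is an upper semicontinuous, hence measurable, function of the path. For $u\in\cC$, by \eqref{eq:holder},
\begin{equation}\label{eq:sup}
\int\sup_t|u_{\omega^n}(t)|\dd P\le\|Lf\|\,\|u\|+\Big(W_n(u)\int\ell_n\dd P\Big)^{1/2}\le C\,E_1(u)^{1/2}.
\end{equation}
Hence the law of $y_{n,i}$ has finite energy.

The times $(\tau_{n,i})_i$ are dense in $[0,\ell_n]\setminus O_{\omega^n}$, and $u_{\omega^n}$ is affine on the components of $O_{\omega^n}$. By Lemma~\ref{l:F}$(iii)$ we get $F((\tau_{n,i},u(y_{n,i}))_i)=e_{\omega^n}(u)$. By Lemma~\ref{l:F}$(ii)$ and monotone convergence, there is $M_n\ge n$ with
\begin{equation}\label{eq:lower}
\int F\big((\tau_{n,i},\varphi_k(y_{n,i}))_{i\le M_n}\big)\dd P>W_n(\varphi_k)-\frac1n,\qquad k\le n .
\end{equation}
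Being non-negative and lower semicontinuous on $\R^{2M_n}$, the function $F$ is an increasing limit of bounded Lipschitz functions, and one of these already satisfies \eqref{eq:lower}. Thus there is $\delta_n>0$ such that \eqref{eq:lower} remains true whenever each of the $2M_n$ arguments of $F$ is changed by at most $\delta_n$ in $L^1(P)$.

\paragraph{2. Insertion of loops}
Choose $\eps_n>0$ with
\begin{equation}\label{eq:epsn}
M_n\eps_n\le2^{-n}\min\{\eps,\delta_1,\dots,\delta_n\},\qquad \eps_nE(\varphi_k)^{1/2}\le\delta_n\quad(k\le n).
\end{equation}
For each $i\le M_n$, apply Lemma~\ref{l:loops} to $\eps_n$ and the law of $y_{n,i}$. Disintegrating the resulting measure over its base point, and using a new coordinate of $\Omega$, we realize it as the law of a random loop based at $y_{n,i}$. Let $x_{n,i}$ be the midpoint of this loop.

Define $\omega^{n+1}$ by inserting the $i$-th loop into $\omega^n$ at time $\tau_{n,i}$, for all $i\le M_n$, in order of $i$ when times coincide. Each old mark keeps its point in $K$, while its time is delayed by the durations of the loops inserted strictly before it. The midpoints of the loops become new marks. By additivity of $e$ and $j$,
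\[
\int(\ell_{n+1}-\ell_n)\dd P\le M_n\eps_n,\qquad W_{n+1}-W_n\preceq M_n\eps_nE,
\]
so \eqref{eq:induction} holds for $n+1$.

\paragraph{3. The limit network}
The durations $\ell_n$ increase to some $\ell_\infty$ with $\int\ell_\infty\dd P\le E(f)+\eps$. On $\cC$, the forms $W_n$ increase to a form $W_\infty\preceq(1+\eps)E$. The time of each mark increases a.e.\ to a limit in $[0,\ell_\infty]$. The marks, with these limit times, define a network. Let $N$ be its energy.

\smallskip
\emph{Claim: $N=W_\infty$ on $\cC$.}
Let $u\in\cC$. Any finite set of marks is present on $\omega^n$ for large $n$, and $u_{\omega^n}$ is a competitor for $F$ at their current times. By Lemma~\ref{l:F}$(i)$--$(ii)$, the integrand of $N(u)$ is at most $\lim_ne_{\omega^n}(u)$. Thus $N\le W_\infty$ by monotone convergence.

Conversely, the limit time $t_{n,i}$ of the mark $x_{n,i}$ satisfies
\begin{equation}\label{eq:shift}
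0\le t_{n,i}-\tau_{n,i}\le\ell_\infty-\ell_n,
\end{equation}
and $\int(\ell_\infty-\ell_n)\dd P\le\sum_{r\ge n}2^{-r}\delta_n\le\delta_n$ by \eqref{eq:epsn}. Moreover $\int|\varphi_k(x_{n,i})-\varphi_k(y_{n,i})|\dd P\le\delta_n$ for $k\le n$, by Lemma~\ref{l:loops} and \eqref{eq:epsn}. By the choice of $\delta_n$,
\[
N(\varphi_k)\ge\int F\big((t_{n,i},\varphi_k(x_{n,i}))_{i\le M_n}\big)\dd P>W_n(\varphi_k)-\frac1n,\qquad n\ge k.
\]
Hence $N$ and $W_\infty$ agree on all $\varphi_k$. Both are quadratic forms bounded by $2E$ on $\cC$, and the claim follows.

\smallskip
The claim proves $(i)$. Using the two initial marks, \eqref{eq:holder} and the Cauchy--Schwarz inequality, for every $u\in L^2(\lambda)$ with $N(u)<\infty$,
\[
\scal{Lf}{u}^2=\Big(\int\big(u(\omega^1_{\ell_1})-u(\omega^1_0)\big)\dd P\Big)^2\le N(u)\int\ell_\infty\dd P,
\]
which proves $(ii)$.

Finally let $E$ be jump-free. Then $W_n^\natural=0$ by \eqref{eq:induction} and Lemma~\ref{l:paths}$(ii)$, so $N^\natural=0$ and $\omega^n$ takes its values in $K$. Therefore $\tau_{n,i}=q_i\wedge\ell_n$, and $t_{n,i}\to q_i\wedge\ell_\infty$ as $n\to\infty$ by \eqref{eq:shift}. The times of the marks are thus dense in $[0,\ell_\infty]$.
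\end{proof}

\subsection{Decomposition of forms: compact case}\label{ss:compact}

\begin{theorem}[Decomposition: admissible forms]\label{t:compact}
Every admissible form coincides on all of $L^2(\lambda)$ with the energy of a network. If the form is jump-free, the network may be chosen gapless.
\end{theorem}

\begin{proof}
For a closed quadratic form $Q$ and $g\in L^2(\lambda)$ set
\[
\Lambda_g(Q):=\min_{u\in L^2(\lambda)}\big(Q(u)+\|u-g\|^2\big).
\]
Then $\|g\|^2-\Lambda_g(Q)$ is the Legendre transform of $Q+\|\cdot\|^2$ at $2g$, and $g\mapsto\Lambda_g(Q)^{1/2}$ is $1$-Lipschitz. By the Fenchel--Moreau Theorem, $Q$ is determined by the values $\Lambda_g(Q)$ for $g$ in a dense set.

\paragraph{1. One step}
\emph{Claim: Let $E=N+R$ on $L^2(\lambda)$, with $N$ the energy of a network and $R$ admissible. Given $g\in L^2(\lambda)$ and $\eta>0$, we can write $R=N'+R'$, with $N'$ the energy of a network and $R'$ admissible, in such a way that $\Lambda_g(N+N')\ge\Lambda_g(E)-2\eta$.}

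\smallskip
Put $\Psi(u):=N(u)+\|u-g\|^2$, and let $u_\beta$ minimize $\Psi+R^{(\beta)}$. The $u_\beta$ are bounded in $L^2(\lambda)$; let $\bar u$ be a weak limit point as $\beta\to\infty$. By monotonicity in $\beta$ and weak lower semicontinuity, $\Psi(\bar u)+R^{(\alpha)}(\bar u)\le\lim_\beta\Lambda_g(N+R^{(\beta)})$ for every $\alpha$. Letting $\alpha\to\infty$ shows that this limit is $\Lambda_g(E)$. Fix $\beta$ with $\Lambda_g(N+R^{(\beta)})\ge\Lambda_g(E)-\eta$.

Since $\Psi$ is convex and $R^{(\beta)}$ is a bounded form, minimality gives $\Psi(u)+2R^{(\beta)}(u_\beta,u-u_\beta)\ge\Psi(u_\beta)$ for all $u$. Hence
\begin{equation}\label{eq:tangent}
\Psi(u)+2R^{(\beta)}(u_\beta,u)-R^{(\beta)}(u_\beta)\ge\Lambda_g(E)-\eta,\qquad u\in L^2(\lambda).
\end{equation}
Let $L_R$ be the generator of $R$, and $f:=\beta(\beta-L_R)^{-1}u_\beta$. Then $-L_Rf=\beta(u_\beta-f)$, so that
\begin{equation}\label{eq:resolvent}
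R^{(\beta)}(u_\beta,u)=\scal{-L_Rf}{u},\qquad R^{(\beta)}(u_\beta)=R(f)+\beta\|u_\beta-f\|^2\ge R(f).
\end{equation}
Apply Proposition~\ref{p:key} to $R$, $f$ and $\eps$, and let $N'$ be the resulting energy divided by $1+2\eps$. Then $N'\preceq\frac{1+\eps}{1+2\eps}R$. By lower semicontinuity $N'\le R$ on $\dom R$, so $N'$ is continuous on $\dom R$. By Lemma~\ref{l:subtract}, $R':=R-N'$ is admissible with domain $\dom R$. The identity $R=N'+R'$ also holds outside $\dom R$, where both sides are infinite.

By Proposition~\ref{p:key}$(ii)$ and the inequality of arithmetic and geometric means,
\[
2\scal{-L_Rf}{u}\le N'(u)+(1+2\eps)(R(f)+\eps),\qquad u\in L^2(\lambda).
\]
Together with \eqref{eq:tangent} and \eqref{eq:resolvent}, this yields
\[
\Psi(u)+N'(u)\ge\Lambda_g(E)-\eta+R(f)-(1+2\eps)(R(f)+\eps).
\]
Since $f$ does not depend on $\eps$, the claim follows for small $\eps$.

\paragraph{2. Exhaustion}
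Let $(g_n)$ run infinitely often through each element of a countable dense subset of $L^2(\lambda)$. Start from $N_0=0$ and $R_0=E$, and apply the claim at the $n$-th step with $g=g_n$ and $\eta=1/n$. This gives $E=N_n+R_n$, where $N_n$ is the $n$-th partial sum of a series of network energies and $\Lambda_{g_n}(N_n)\ge\Lambda_{g_n}(E)-2/n$. The sum $N$ of the series is the energy of a network, and $N\le E$. Therefore $\Lambda_g(N)=\Lambda_g(E)$ on a dense set of $g$, that is, $N=E$.

If $E$ is jump-free, so is every $R_n$, and all the networks used are gapless.
\end{proof}

\subsection{Decomposition of forms: general case}\label{ss:general}

\begin{theorem}[Decomposition into strings]\label{t:main}
Let $(X,\mathcal X,\mu)$ be a $\sigma$-finite standard Borel space. Every symmetric Dirichlet form $E$ on $L^2(\mu)$ coincides on all of $L^2(\mu)$ with the energy of a superposition of strings over $(X,\mu)$. If $E$ is strongly local, all strings may be chosen to be diffusions.
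\end{theorem}

\begin{proof}
Adjoin to $X$ a point $\partial$, at which functions on $X$ are given the value $0$. Let $(\varphi_k)$ be a sequence of bounded Borel functions, dense in $\dom E$, and let $X'$ be the conegligible set of Lemma~\ref{l:model}. By Lemmas~\ref{l:cemetery} and~\ref{l:model} and Theorem~\ref{t:compact}, there is a network $(\Omega,P,(t_i,x_i)_{i\in\N})$ on $(X\cup\{\partial\},\mu+\delta_\partial)$ with
\[
E(u)=\int F\big((t_i,u(x_i))_i\big)\dd P,\qquad u\in L^2(\mu).
\]
It is gapless if $E$ is strongly local. It remains to cut it at $\partial$ and to distribute $\mu$ over the pieces.

\paragraph{1. Intervals}
After removing a negligible subset of $\Omega$, we may assume for every $\xi\in\Omega$ that all $x_i$ lie in $X'\cup\{\partial\}$, and that the interpolants $h_k=h_k^\xi$ of $(t_i,\varphi_k(x_i))_i$ exist. Let $C_\xi:=\bigcap_k\{h_k=0\}$. Since the $\varphi_k$ separate the points of $X'\cup\{\partial\}$,
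\[
t_i=t_l\ \Rightarrow\ x_i=x_l,\qquad\qquad t_i\in C_\xi\ \Leftrightarrow\ x_i=\partial .
\]
Let $Z_0$ be the set of pairs $\zeta=(\xi,i)$ such that $t_i\notin C_\xi$ and the component $I_\zeta$ of $\R\setminus C_\xi$ containing $t_i$ contains no $t_l$ with $l<i$. The functions $h_k^\xi(t)$ are measurable in $\xi$ and continuous in $t$, so $Z_0$ and the endpoints of $I_\zeta$ are measurable. Give $Z_0$ the product of $P$ and the counting measure. Set $\gamma_\zeta(t_l):=x_l$ if $t_l\in I_\zeta$, and $\gamma_\zeta:=x_i$ at all other times.

\paragraph{2. Measures}
Choose an integrable function $a>0$ on $\Omega$. The restriction to $X$ of $\sum_l2^{-l}(x_l)_\sharp(aP)$ has a finite density $\rho$ with respect to $\mu$. Put
\[
m_\zeta:=\sum_{l\,:\,t_l\in I_\zeta}\frac{2^{-l}a(\xi)}{1+\rho(x_l)}\,\delta_{t_l},\qquad\zeta=(\xi,i)\in Z_0 .
\]
Every mark with $x_l\ne\partial$ belongs to exactly one string. Hence these strings contribute $\frac{\rho}{1+\rho}\mu$ to $\int\mu_\zeta\dd\nu$. Let $Z:=Z_0\sqcup X$, where the second part has the measure $\frac1{1+\rho}\mu$, and $x\in X$ indexes the string $(\R,\delta_0)$ with $\gamma_x\equiv x$. These additional strings have zero energy. We have obtained a superposition of strings over $(X,\mu)$. Call its energy $E'$.

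\paragraph{3. Energy}
For a Borel function $u$ on $X$ and $\xi\in\Omega$,
\[
\sum_{i\,:\,(\xi,i)\in Z_0}S_{(\xi,i)}(u\circ\gamma_{(\xi,i)})=\inf\{\Dir(h):h(t_l)=u(x_l)\text{ for all }l,\ h=0\text{ on }C_\xi\}.
\]
Indeed, a competitor on the right splits into its restrictions to the components of $\R\setminus C_\xi$, and competitors for the strings with summable energies add up to a competitor on the right. The right-hand side is at least $F((t_l,u(x_l))_l)$, with equality for $u=\varphi_k$. Therefore $E'\ge E$ on $L^2(\mu)$, and $E'(\varphi_k)=E(\varphi_k)$ for all $k$. Since $E'$ is lower semicontinuous and $(\varphi_k)$ is dense in $\dom E$, also $E'\le E$.

\paragraph{4. The strongly local case}
Here we may assume that $T:=\overline{\{t_l\}_l}$ is always an interval. The $h_k$ are constant on each component of $\R\setminus T$, so the finite endpoints of $I_\zeta$ lie in $T$. Thus $\supp m_\zeta=\overline{I_\zeta\cap T}$ is an interval containing them.
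\end{proof}

\begin{remark}
The maps $\gamma_\zeta$ are not claimed to be injective, since every detour is traversed twice. If $Z$ is not negligible, $\nu$ may be taken to be a probability measure. Indeed, replacing $\nu$ by $w\nu$ with $w>0$ is compensated by dilating the string of index $\zeta$ by $w(\zeta)$ and dividing its mass by $w(\zeta)$.
\end{remark}

\subsection{Decomposition into arcs: strongly local case}\label{ss:arcs}
If functions are evaluated through their quasi-continuous versions, detours are not needed. We then obtain injective curves, at the price of representing $E$ only on its domain. We refer to \cite{MR} for quasi-regularity, nests and quasi-continuity.

For a strongly local quasi-regular form, let $\Gamma(u)$ be the energy measure of $u\in\dom E$, normalized to have mass $E(u)$. It depends continuously on $u$ in total variation, and for bounded $u$ it is determined by
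\begin{equation}\label{eq:Gamma}
\int\tilde v\dd\Gamma(u)=E(u,uv)-\tfrac12E(u^2,v),\qquad v\in\dom E\cap L^\infty(\mu).
\end{equation}
An \emph{arc} is a continuous injective map $[0,1]\to X$.

\begin{theorem}[Decomposition into arcs]\label{t:arcs}
Let $X$ be a metrizable Luzin space with a $\sigma$-finite Borel measure $\mu$, and let $E$ be a quasi-regular strongly local Dirichlet form on $L^2(\mu)$. There is a $\sigma$-finite Borel measure $\pi$ on $C([0,1];X)$, concentrated on arcs, such that
\begin{enumerate}[$(i)$]
\item for every $E$-nest, $\pi$-a.e.\ arc is contained in some member of the nest;
\item for every $u\in\dom E$ with quasi-continuous version $\tilde u$, the function $\tilde u\circ\gamma$ is absolutely continuous for $\pi$-a.e.\ $\gamma$, and
\begin{equation}\label{eq:arcs}
E(u)=\int\!\!\int_0^1|(\tilde u\circ\gamma)'|^2\dd t\dd\pi(\gamma),\qquad
\Gamma(u)=\int\gamma_\sharp\big(|(\tilde u\circ\gamma)'|^2\dd t\big)\dd\pi(\gamma).
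\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
By \cite[Thm.~3.7]{CMR}, $E$ is quasi-homeomorphic to a regular form. A quasi-homeomorphism restricts to homeomorphisms between the members of two nests, so $(i)$ allows us to pull arcs back. We may thus assume that $E$ is regular on a locally compact separable metric space $X$.

Let $K=X\cup\{\partial\}$ be the one-point compactification, $\cC_0:=\dom E\cap C_c(X)$, and $\cC:=\R\oplus\cC_0$. Then Assumption~\ref{ass} holds for the measure $\lambda$ of Lemma~\ref{l:cemetery}, and the form $E^\partial$ of that lemma is admissible and jump-free.

\paragraph{1. Lines of current are injective}
Let $R$ be admissible and jump-free, and let $f$ be in the domain of its generator. Let $\pi$ be given by Proposition~\ref{p:flow} with \eqref{eq:charges}, and extend $W_\pi$ to $\dom R$ by continuity. By Lemma~\ref{l:paths}$(ii)$, a.e.\ path takes its values in $K$.

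\smallskip
\emph{Claim: $W_\pi(f)=R(f)$, and $\pi$-a.e.\ path is injective on $[0,\ell]$.}
Take $u_k\in\cC$ converging to $f$ in $\dom R$ at a summable rate. For a.e.\ $\omega$, the functions $u_k\circ\omega$ converge uniformly on $[0,\ell]$ to an absolutely continuous function $h_\omega$. Their derivatives converge to $h'_\omega$ in $L^2$ of the finite measure $\one_{\{t<\ell\}}\dd t\dd\pi$. Hence
\[
\int\!\!\int_0^\ell h_\omega'\dd t\dd\pi=\lim_kR(f,u_k)=R(f),\qquad\int\!\!\int_0^\ell|h_\omega'|^2\dd t\dd\pi=W_\pi(f)\le R(f),
\]
and therefore
\[
0\le\int\!\!\int_0^\ell(h_\omega'-1)^2\dd t\dd\pi=W_\pi(f)-2R(f)+\int\ell\dd\pi\le0 .
\]
So $W_\pi(f)=R(f)$, and $h_\omega$ is strictly increasing. Since $\omega_s=\omega_t$ implies $h_\omega(s)=h_\omega(t)$, the claim follows.

\paragraph{2. Exhaustion}
Let $(\varphi_n)$ run infinitely often through each element of a countable subset of $\cC$ which is dense in $\dom{E^\partial}$. Start with $R_1:=E^\partial$. Given $R_n$, choose $f_n$ in the domain of its generator with $R_n(f_n-\varphi_n)\le n^{-2}$. Let $\pi_n$ be the corresponding measure from Step~1, and set $R_{n+1}:=R_n-\frac12W_{\pi_n}$. This form is admissible and jump-free by Lemma~\ref{l:subtract}. Since $R_{n+1}(f_n)=\frac12R_n(f_n)$ and $R_{n+1}\le R_n$,
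\[
R_{n+1}(\varphi_n)^{1/2}\le2^{-1/2}R_n(\varphi_n)^{1/2}+2/n .
\]
Thus the decreasing limit of the forms $R_n$ vanishes on a dense set, and hence on $\cC$. That is, $E^\partial=\frac12\sum_nW_{\pi_n}$ on $\cC$.

\paragraph{3. Arcs}
An injective path visits $\partial$ at most once. Divide each component of $(0,\ell)\setminus\omega^{-1}(\partial)$ into countably many non-overlapping compact intervals, by an affine image of a fixed such division of $(0,1)$. Reparametrize the restriction of $\omega$ to each of these intervals $[a,b]$ affinely on $[0,1]$, and give it the weight $(b-a)^{-1}$. This preserves the energy. Summing over the intervals and integrating against $\frac12\sum_n\pi_n$, we obtain a measure $\pi$ on arcs in $X$ which satisfies the first identity in \eqref{eq:arcs} for $u\in\cC_0$. It is $\sigma$-finite: if $(u_k)\subset\cC_0$ separates points, then $\sum_kc_k\int_0^1|(u_k\circ\gamma)'|^2\dd t$ is a.e.\ positive, and it is integrable for suitable $c_k>0$.

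\paragraph{4. Nests}
As in \eqref{eq:sup}, $\int\sup_t|u(\omega_t)|\dd\pi_n\le C_nE_1(u)^{1/2}$ for $u\in\cC_0$. The capacity of a compact set $B\subset X$ is the infimum of $E_1(u)$ over $u\in\cC_0$ with $u\ge1$ on $B$, \cite[Lem.~2.2.7]{FOT}. Hence
\[
\pi_n\{\omega\text{ meets }B\}\le C_n\operatorname{Cap}(B)^{1/2}
\]
for compact $B$, and then for open $B\subset X$ by $\sigma$-compactness. If $(F_k)$ is a nest and $U\subset X$ is open and relatively compact, then $\operatorname{Cap}(U\setminus F_k)\to0$ by \cite[Thm.~1.3.14]{CF}. So $\pi_n$-a.e.\ path avoids $U\setminus F_k$ for some $k$. Every arc lies in one of countably many such sets $U$, and $(i)$ follows. In particular, $\pi$-a.e.\ arc avoids any given exceptional set.

\paragraph{5. Extension to the domain}
For $u\in\dom E$ take $u_k\in\cC_0$ with $E_1(u_k-u)\le4^{-k}$ and $u_k\to\tilde u$ quasi-everywhere, \cite[Thm.~2.1.4]{FOT}. For a.e.\ $\gamma$ we have $u_k\circ\gamma\to\tilde u\circ\gamma$ pointwise, by Step~4. The derivatives converge in $L^2(\mathrm dt\otimes\pi)$, and in $L^2(0,1)$ for a.e.\ $\gamma$. This proves the absolute continuity and the first identity in \eqref{eq:arcs}. Inserting that identity in \eqref{eq:Gamma} and using the product rule along each arc gives the second identity for bounded $u$. The general case follows by continuity.
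\end{proof}

\subsection{Some examples}\label{ss:examples}

\begin{example}[Jumps and killing]
The string $(\R,\delta_0+\delta_1)$ has energy $(w(1)-w(0))^2$, and the string $((0,\infty),\delta_1)$ has energy $w(1)^2$. These are the integrands of the jumping and killing parts of the Beurling--Deny formula.
\end{example}

\begin{example}[Non-uniqueness]
For every orthonormal basis $(v_i)$ of $\R^d$,
\[
\int_{\R^d}|\nabla u|^2\dd x=\sum_{i=1}^d\int_{\R^d}\int_0^1\Big|\frac{\mathrm d}{\mathrm dt}u(x+tv_i)\Big|^2\dd t\dd x .
\]
Unlike the ergodic decomposition, the decomposition into strings is therefore not unique, and its measures $\mu_\zeta$ are not carried by pairwise disjoint sets.
\end{example}

\begin{example}[The diffusion part alone may not be closable]
Let $m$ be Lebesgue measure restricted to a Cantor set $C\subset[0,1]$ with $\supp m=C$, and let $(a_n,b_n)$ be the bounded gaps of $C$. For smooth $u$,
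\[
S_{\R,m}(u)=\int_C|u'|^2\dd t+\sum_n\frac{(u(b_n)-u(a_n))^2}{b_n-a_n}.
\]
The first term is not closable on $L^2(m)$, by Hamza's theorem. So Theorem~\ref{t:main} cannot be obtained by treating the parts of the Beurling--Deny formula separately.
\end{example}

\begin{example}[Fractals]
Theorem~\ref{t:arcs} applies to Brownian motion on the Sierpi\'nski gasket and on the Sierpi\'nski carpet. Thus their energy measures are exact integrals of one-dimensional energies. The theorem gives absolute continuity along the arcs for functions of finite energy; it does not assert that the arcs are rectifiable for the Euclidean distance.
\end{example}

\subsection{Some applications}\label{ss:appl}

\paragraph{Closability}
We consider $E(u):=\int G(u)\dd\mu$ for $u\in\mathcal A$, in either of the following settings.
\begin{enumerate}[$(a)$]
\item $X\subset\R^d$ is open, $\mu$ is a Radon measure on $X$, and $A$ is a locally $\mu$-integrable field of symmetric non-negative matrices. Here $\mathcal A=C_c^\infty(X)$ and $G(u)=\scal{A\nabla u}{\nabla u}$.
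\item $X$ is a separable Banach space, $\mu$ is a finite Borel measure with full support, and $H$ is a separable Hilbert space, densely and continuously embedded in $X$. Here $\mathcal A=\mathcal FC_b^\infty$ is the space of smooth cylinder functions, and $G(u)=|\nabla_Hu|_H^2$.
\end{enumerate}
The form is \emph{closable} if $E(u_n)\to0$ for every $E$-Cauchy sequence $(u_n)\subset\mathcal A$ tending to $0$ in $L^2(\mu)$.

\begin{theorem}[Hamza's theorem in any dimension]\label{t:hamza}
In either setting, $(E,\mathcal A)$ is closable if and only if there is a $\sigma$-finite measure $\pi$ on $C([0,1];X)$ such that, for every $u\in\mathcal A$, one has $u\circ\gamma\in H^1(0,1)$ for $\pi$-a.e.\ $\gamma$ and
\begin{equation}\label{eq:hamza}
G(u)\,\mu=\int\gamma_\sharp\big(|(u\circ\gamma)'|^2\dd t\big)\dd\pi(\gamma).
\end{equation}
The measure $\pi$ may then be taken to be concentrated on arcs. In setting $(a)$, the condition means that $\pi$ is concentrated on $H^1([0,1];\R^d)$ and
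\[
A\,\mu=\int\gamma_\sharp(\dot\gamma\otimes\dot\gamma\dd t)\dd\pi(\gamma).
\]
\end{theorem}

\begin{proof}
Suppose that the form is closable. Its closure is a strongly local Dirichlet form with $\Gamma(u)=G(u)\mu$ on $\mathcal A$. It is regular on $\supp\mu$ in setting $(a)$, \cite[\S3.1]{FOT}, and quasi-regular in setting $(b)$, \cite[\S IV.4b]{MR}. So \eqref{eq:hamza} follows from Theorem~\ref{t:arcs}.

Conversely, assume \eqref{eq:hamza}, and let $(u_n)$ be $E$-Cauchy with $u_n\to0$ in $L^2(\mu)$. It suffices to show that $E(u_n)\to0$ along a subsequence. We may thus assume that $u_n\to0$ outside a $\mu$-negligible Borel set $B$, and that $E(u_{n+1}-u_n)\le4^{-n}$. Then $g_n:=(u_n\circ\gamma)'$ converges to some $g$ in $L^2(\mathrm dt\otimes\pi)$, and in $L^2(0,1)$ for a.e.\ $\gamma$.

Let $V_\gamma:=\{t:g_n(t)\ne0\text{ for some }n\}$. Clearly $g=0$ a.e.\ outside $V_\gamma$. Evaluating \eqref{eq:hamza} on $B$ shows that, for a.e.\ $\gamma$, we have $\gamma(t)\notin B$ for a.e.\ $t\in V_\gamma$. If $V_\gamma$ has positive measure, $u_n\circ\gamma$ therefore converges at some point, hence uniformly, to a function $h$ with $h'=g$ and $h=0$ a.e.\ on $V_\gamma$. It follows that $g=0$ a.e.\ on $V_\gamma$ as well. Thus $E(u_n)=\|g_n\|^2_{L^2(\mathrm dt\otimes\pi)}\to0$.

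In setting $(a)$, the matrix identity follows from \eqref{eq:hamza} by polarization, applied to coordinate functions cut off outside an exhausting sequence of compact sets. The converse is the chain rule.
\end{proof}

For $d=1$ and an arc $\gamma\in H^1$, the measure $\gamma_\sharp(\dot\gamma^2\dd t)$ has density $a=|\dot\gamma|\circ\gamma^{-1}$ on the interval $\gamma([0,1])$, and $\int a^{-1}\dd x\le1$ on that interval. Weights with integrable reciprocal on an interval are precisely the building blocks in Hamza's condition. Theorem~\ref{t:hamza} says that the sufficient condition of \cite{AR} becomes necessary once parallel lines are replaced by arbitrary families of arcs.

\paragraph{Invariant sets}
A Borel set $A$ is $E$-\emph{invariant} if $E(u)=E(\one_Au)+E(\one_{A^c}u)$ for all $u\in\dom E$. In \cite{DS}, the ergodic components are interpreted heuristically as connected components of the state space. The next statement makes this precise in terms of strings.

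\begin{corollary}\label{c:inv}
For the superposition constructed in Theorem~\ref{t:main}, a Borel set $A$ is $E$-invariant if and only if, for $\nu$-a.e.\ $\zeta$, either $\mu_\zeta(A)=0$ or $\mu_\zeta(A^c)=0$.
\end{corollary}

\begin{proof}
If the condition holds, the identity defining invariance holds on a.e.\ string, and we integrate it. Conversely, let $A$ be invariant. We keep the notation of the proof of Theorem~\ref{t:main}; only $\zeta\in Z_0$ needs to be considered. Let $u:=\sum_kc_k|\varphi_k|$, with $c_k>0$ so small that the series converges uniformly and in $\dom E$. For a.e.\ $\zeta$, the minimizers $h^1$ and $h^2$ in \eqref{eq:string} for $(\one_Au)\circ\gamma_\zeta$ and $(\one_{A^c}u)\circ\gamma_\zeta$ exist.

On $T:=\supp m_\zeta\cup(\R\setminus I_\zeta)$ we have $h^1,h^2\ge0$ and $h^1h^2=0$. As in \eqref{eq:segment} and Lemma~\ref{l:paths}$(ii)$,
\[
\int_\R(h^1)'(h^2)'\dd t=-\sum_{(a,b)}\frac{h^1(a)h^2(b)+h^1(b)h^2(a)}{b-a},
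\]
where the sum runs over the bounded components of $\R\setminus T$. The $\nu$-integral of the left-hand side is $E(\one_Au,\one_{A^c}u)=0$. Hence all terms vanish for a.e.\ $\zeta$.

On $T\cap I_\zeta$ we have $h^1+h^2\ge\sup_kc_k|h_k|>0$, since $I_\zeta$ does not meet $C_\xi$. So $T\cap I_\zeta$ is the disjoint union of its relatively closed subsets $\{h^2=0\}$ and $\{h^1=0\}$. If $\mu_\zeta$ charged both $A$ and $A^c$, both subsets would be non-empty. Some component $(a,b)$ would then have one endpoint in each, giving a non-zero term.
\end{proof}

\paragraph{Direct integrals and semigroups}
Consider a superposition of strings whose energy is a Dirichlet form $E$. Let $m:=\int\delta_\zeta\otimes m_\zeta\dd\nu(\zeta)$ on $Z\times\R$, so that $L^2(m)=\int_Z^\oplus L^2(m_\zeta)\dd\nu(\zeta)$. The form $S(w):=\int_ZS_\zeta(w(\zeta,\cdot))\dd\nu(\zeta)$ is the direct integral of the strings. Its semigroup is $T^\oplus_t=\int_Z^\oplus T_{\zeta,t}\dd\nu(\zeta)$, where $T_{\zeta,t}$ is the semigroup of $S_\zeta$, see \cite[Prop.~2.13]{DS}.

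By Definition~\ref{d:super}$(b)$, the map $\iota u(\zeta,t):=u(\gamma_\zeta(t))$ is an isometry of $L^2(\mu)$ into $L^2(m)$, and $\iota^*$ is the conditional expectation given the point $\gamma_\zeta(t)$. The representation reads $E=S\circ\iota$. The operator $\iota^*T^\oplus_t\iota$ describes the following move: choose a random string through the current point, and run its one-dimensional process for time $t$.

\begin{corollary}\label{c:product}
For every symmetric Dirichlet form on $L^2(\mu)$ and every $t>0$,
\[
T_t=\lim_{n\to\infty}\big(\iota^*\,T^\oplus_{t/n}\,\iota\big)^n\qquad\text{strongly on }L^2(\mu).
\]
\end{corollary}

\begin{proof}
Let $Q$ be a closed form with semigroup $V_t$, and let $\Pi$ be the orthogonal projection onto a closed subspace in which the elements of $\dom Q$ are dense. By Kato's product formula \cite{Kat}, $(\Pi V_{t/n}\Pi)^n$ converges strongly on that subspace to the semigroup of the restriction of $Q$. Apply this to $Q=S$ and $\Pi=\iota\iota^*$. The restriction is $E$ because $E=S\circ\iota$ holds with equality of domains.
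\end{proof}

\section{Appendix}
We recall two standard reductions, cf.\ \cite[\S A.4]{FOT} for the second. Let $E$ be a Dirichlet form on $L^2(\mu)$, and let $X_\partial:=X\sqcup\{\partial\}$. Functions on $X$ are extended by $0$ at $\partial$, while constants are constant on all of $X_\partial$. Fix $\psi\in L^1(\mu)$ with $0<\psi\le1$, and put $\lambda:=\psi\mu+\delta_\partial$.

\begin{lemma}\label{l:cemetery}
The form $c+v\mapsto E(v)$ on $\R\oplus\dom E$ is closable on $L^2(\lambda)$. Its closure $E^\partial$ is a Dirichlet form with $E^\partial(1)=0$, and $E^\partial(u)=E(u)\in[0,\infty]$ for every $u\in L^2(\mu)$. If $E$ is strongly local, then $E^\partial(|u|)=E^\partial(u)$ on $\R\oplus\dom E$.
\end{lemma}

\begin{proof}
Let $c_n+v_n\to c+v$ in $L^2(\lambda)$, with $v_n\in\dom E$ and $v\in L^2(\mu)$. Evaluating at $\partial$ gives $c_n\to c$. So every subsequence of $(v_n)$ has a further subsequence converging to $v$ $\mu$-a.e., and $E(v)\le\liminf_nE(v_n)$ by \eqref{eq:fatou}. Thus the form is lower semicontinuous on its domain, hence closable, and its closure agrees with $E$ on $L^2(\mu)$. Its domain is clearly dense.

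For a $1$-Lipschitz function $\theta$ we have $\theta(c+v)=\theta(c)+(\theta(c+v)-\theta(c))$, and the last bracket is a normal contraction of $v$. This gives the Markov property, which passes to the closure. The choice $\theta=|\cdot|$ gives the last assertion.
\end{proof}

\begin{lemma}\label{l:model}
Let $(\varphi_k)$ be a sequence of bounded Borel functions, dense in $\dom E$. There is a conegligible Borel set $X'\subset X$ such that $\varphi:=(\varphi_k)_k$ is a Borel isomorphism of $X'\cup\{\partial\}$ onto a conegligible Borel subset of the compact space $K:=\supp\varphi_\sharp\lambda\subset\R^\N$. Let $\cC$ be the vector lattice generated by the constants and the coordinates. Then $(K,\varphi_\sharp\lambda,\cC)$ satisfies Assumption~\ref{ass}, and the image of $E^\partial$ under $\varphi$ is admissible. It is jump-free if $E$ is strongly local.
\end{lemma}

\begin{proof}
Take countably many Borel sets of finite measure which cover $X$ and separate its points. Each of their indicators is an a.e.\ limit of a sequence chosen among the $\varphi_k$. Hence $\varphi$ is injective on $X'\cup\{\partial\}$ for some conegligible Borel set $X'\subset\varphi^{-1}(K)$. The first assertion follows from the Luzin--Suslin Theorem.

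The lattice $\cC$ is uniformly dense by the Stone--Weierstrass Theorem. Its pull-back lies in $\R\oplus\dom E$ and contains all functions $c+\varphi_k$. These are dense in $\dom{E^\partial}$, because $\lambda\le\mu$ on $X$. The remaining assertions follow from Lemma~\ref{l:cemetery}.
\end{proof}

\end{document}
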